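# RICE: Randomized Incremental Cuts with Error Feedback Minimize Finite Sums in $\widetilde O(d+nd^{2/3})$ Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the average, or the maximum, of $n$ Lipschitz convex functions on $\mathbb R^d$ can be minimized to accuracy $\varepsilon$ with $(d+nd^{2/3})\,\mathrm{polylog}(nd/\varepsilon)$ evaluations of individual functions and their subgradients. We assume no smoothness, strong convexity, sparsity, or error bound. To our knowledge, the best published high-accuracy bound in this generality is the $O(nd\log(1/\varepsilon))$ of cutting-plane methods. For $n\le d^{1/3}$ our bound is optimal up to logarithmic factors: the whole sum costs no more than a single function. The same bound holds for convex feasibility problems given by projections, with no regularity assumption on the sets.

## 1 Introduction

Much of large-scale optimization rests on the fact that one term of a sum is cheaper to evaluate than the sum. For the problem

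$$\operatorname*{minimize}_{x\in\mathcal X}\ \frac1n\sum_{i=1}^n f_i(x),\qquad \mathcal X\subseteq\mathbb R^d, \tag{1.1}$$

the natural unit of cost is therefore a *query*: the value and a subgradient of one $f_i$ at one point.

Incremental methods turn a product into a sum. If the terms are $L$-smooth and their average is $\mu$-strongly convex, gradient descent spends $n\cdot L/\mu$ queries per digit of accuracy, while SVRG and SAGA spend $n+L/\mu$ [14, 11]. Davis's SMART algorithm [10] carries this mechanism over to proximal maps, projections and other operators. Its linear rate still depends on an error-bound constant, which may be arbitrarily bad. Davis asks both when such a constant exists and what can be proved without one.

Cutting-plane methods need no such constant. They gain a digit in $O(d)$ iterations on every Lipschitz convex problem. But each iteration evaluates every term, so the cost is again a product, $n\cdot d$. Dong et al. [12] reduce it when each term depends on few coordinates, and they note that for dense terms their bound returns to $nd$.

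We break this product for arbitrary convex terms:

$$\boxed{\ \widetilde O\big(d+n\,d^{2/3}\big)\text{ queries suffice to solve (1.1) to high accuracy.}\ }$$

The obstacle is that, at the center of the current localization set, perhaps only one of the $n$ terms supplies a useful cut. Finding it takes a pass through the data, and after the cut the useful term may be a different one.

Our algorithm, Randomized Incremental Cuts with Error feedback (RICE), also makes progress when cuts are scarce. It keeps a feasible point, surrounded by a Gaussian that lies mostly inside each constraint, and moves this point toward an average of recent centers. Three ingredients keep the Gaussian inside:

1. A center whose motion is controlled in two norms at once: its path length in one, and its sum of squared steps in the other.
2. A measure of Gaussian depth that cannot decrease when the covariance shrinks.
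3. A feedback rule that stops the errors of any one constraint from adding up coherently.

## 2 Assumptions and Notation

We first solve a geometric problem, to which (1.1) is reduced in Section 5. Let $C_1,\dots,C_n\subseteq\mathbb R^d$ be closed convex sets, and let $K=\bigcap_iC_i$. A query to $C_i$ at $x$ either confirms that $x\in C_i$, or returns $g\ne0$ with $\langle g,x'-x\rangle\le0$ for all $x'\in C_i$. The oracles are fixed measurable maps. We are given

- a point $y^0$ such that every $C_i$ contains the unit ball around $y^0$;
- a nonempty compact convex *target set* $\Omega_0$ of diameter at most $6\sqrt d$.

We count queries only. Computation between queries is free, as is usual in oracle complexity.

For $M\succ0$ we write $\|x\|_M^2=\langle x,Mx\rangle$. An *$\varepsilon$-ball* is a Euclidean ball of radius $\varepsilon$, and $\Phi$ is the standard normal distribution function. Given $\varepsilon,\delta\in(0,1/2]$, put

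$$t=\Big\lceil t_0+\log\frac{nd}{\varepsilon\delta}\Big\rceil,$$

where $t_0$ is a large absolute constant. We use without comment any numerical inequality that holds for all large $t$. The notation $\widetilde O$ hides powers of $t$. The remaining parameters are

$$\theta=d^{-1/3},\qquad \kappa=t^{-13}d^{-1/3},\qquad \lambda=t^{-12}d^{-2/3},\qquad T=\lceil t/\kappa\rceil,\qquad \Lambda=dt^5 .$$

## 3 The RICE Algorithm

RICE maintains a point $y\in K$ and a localization set $\Omega$ with $\Omega_0\cap K\subseteq\Omega\subseteq\Omega_0$. The center of $\Omega$ depends on two matrices $A,Q\succeq I$. Let $z,z'\sim N(0,A)$ be independent, and define

$$G(w)=\min_{a\in\mathbb R^d}\ \mathbb E\max_{x\in\Omega}\Big\{\langle w+z',x\rangle+\tfrac12\|x-a\|_Q^2\Big\},\qquad W=\mathbb E\,G(z),\qquad c=\mathbb E\,\nabla G(z). \tag{3.1}$$

Appendix A shows that $G$ is convex and differentiable and that $c\in\Omega$. Without the quadratic term, $c$ would be a Steiner point of $\Omega$. Without the Gaussians, it would be the center of the smallest $Q$-ball containing $\Omega$. We also set

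$$V=t^3\log\det A+\log\det Q,\qquad J=W-V,\qquad P=t^8\big(dQ+\theta^{-2}A\big).$$

If $\Omega$ contains an $\varepsilon$-ball, let $\mathrm{Fit}(\Omega;A,Q)$ be a triple $(\Omega,A',Q')$ that minimizes $J$ over $A'\succeq A$ and $Q'\succeq Q$. A *state* is an output of Fit with $J\le td$. We write $c(s)$, $P(s)$, and so on for the quantities attached to a state $s$.

A state $s'=(\Omega',A',Q')$ *follows* $s=(\Omega,A,Q)$ if $\Omega'\subseteq\Omega$, $A'\succeq A$, $Q'\succeq Q$ and $J(s')\le J(s)$. The *cost* of this transition is

$$\chi(s,s')=\big(J(s)-J(s')\big)+\big(V(s')-V(s)\big)\ \ge 0 .$$

All queries are made by one subroutine. It tests a Gaussian placed a fraction $\theta$ of the way from $y$ to the center, and it cuts until the test succeeds.

> **Procedure** $\mathrm{Repair}(s,i,v)$, where $s=(\Omega,A,Q)$ and $\|v\|_A\le1$. Set $s'=s$ and $u=c(s)+v$, and repeat:
>
> 1. **Test.** Draw $t^3$ independent vectors $\zeta\sim N(0,P(s')^{-1})$, and query $C_i$ at each point $x=y+\theta(u-y)+\zeta$. If all lie in $C_i$, return $s'$, $u$ and $\chi=\chi(s,s')$.
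> 2. **Cut.** Otherwise take the first rejected $x$ and its normal $g$. Let $\Omega''=\{x'\in\Omega(s'):\langle g,x'-x\rangle\le0\}$. If $\Omega''$ contains no $\varepsilon$-ball, halt the whole algorithm with FAIL.
> 3. **Refit.** Let $s''=\mathrm{Fit}(\Omega'';A,Q)$. If $J(s'')>J(s')-1$, halt with FAIL. Otherwise set $s'=s''$ and $u=c(s')$.

Step 3 always refits from the matrices of the *input* state; Lemma 2 depends on this. The returned state follows $s$, and $\chi$ is at least the number of cuts. Hence

$$\text{either }\ \chi=0\ \text{ and }\ u=c(s)+v,\qquad\text{or }\ \chi\ge1\ \text{ and }\ u=c(s'). \tag{3.2}$$

In the main loop, $e_i$ accumulates the differences between the points verified for $C_i$ and the common centers. The control $v_i$ pushes $e_i$ back toward zero.

> **Algorithm 1 (RICE).** If $\Omega_0$ contains no $\varepsilon$-ball, return FAIL. Set $y=y^0$ and $s=\mathrm{Fit}(\Omega_0;I,I)$. Run $\lceil 2t/\theta\rceil$ epochs, and return $y$.
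>
> An epoch begins by setting $P_0=P(s)$, and $e_i=0$, $b_i=0$ for all $i$. It then repeats the following iteration until $T$ passes have been accepted.
>
> 1. **Weights and controls.** With $s=(\Omega,A,Q)$, set
> $$r_i=\sqrt{1+\lambda^2\|e_i\|_{P_0}^2},\qquad \xi_i=\frac{\lambda^2P_0e_i}{r_i},\qquad \omega_i=\|\xi_i\|_{(A+Q)^{-1}},\qquad v_i=-\frac{(A+Q)^{-1}\xi_i}{\omega_i},$$
> with $v_i=0$ if $\xi_i=0$. Let $\pi$ be the probability vector with $\pi_i\propto(\kappa+\omega_i)\exp(r_i+t\kappa b_i)$.
> 2. **Incremental step, with probability $n/(n+1)$.** Draw $i$ with probability $\frac{\pi_i}2+\frac1{2n}$. Replace $s$ by the state returned by $\mathrm{Repair}(s,i,v_i)$.
> 3. **Pass, otherwise.** Compute $(s_i,u_i,\chi_i)=\mathrm{Repair}(s,i,v_i)$ for every $i$, always from the same $s$. The pass is *accepted* if
> $$\max_i\chi_i\le d^{1/3}\qquad\text{and}\qquad\sum_i\pi_i\chi_i\le\frac1{2t}. \tag{3.3}$$
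> In that case record $c(s)$, add $u_i-c(s)$ to each $e_i$, and add $\chi_i$ to each $b_i$. Accepted or not, finish by replacing $s$ with an $s_i$ of largest cost.
>
> The epoch ends with $y\leftarrow y+\frac\theta2(\bar c-y)$, where $\bar c$ is the mean of the $T$ recorded centers.

**Theorem 1 (Complexity and correctness of RICE).** *Under the assumptions of Section 2:*

1. ***Queries.*** *The expected number of queries is $O\big((d+nd^{2/3})\,t^{18}\big)$.*
2. ***Correctness.*** *With probability at least $1-\delta$, both of the following hold. If $\Omega_0\cap K$ contains an $\varepsilon$-ball, RICE does not return FAIL. If RICE returns $y$, then $y\in K$, and $y=\alpha y^0+(1-\alpha)\bar x$ for some $\bar x\in\Omega_0$ and $\alpha\in[0,\varepsilon]$.*

The proof is in Section 6, with its geometric lemmas proved in the appendices.

## 4 Connections with Other Algorithms

| Method | Queries, up to logarithms | Setting |
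|---|---|---|
| SVRG, SAGA, SMART [14, 11, 10] | $n+L/\mu$ | smooth, strongly convex |
| Katyusha [1] | $n+\sqrt{nL/\mu}$ | smooth, strongly convex |
| Stochastic subgradient method | $\varepsilon^{-2}$ | Lipschitz averages |
| Ball acceleration [8, 2] | $n\varepsilon^{-2/3}+\varepsilon^{-2}$ | Lipschitz maxima |
| Cutting planes [19, 18] | $nd$ | Lipschitz averages and maxima |
| Dong et al. [12] | $\sum_i d_i$ | $f_i$ depends on $d_i$ coordinates |
| **RICE** | $d+nd^{2/3}$ | Lipschitz averages and maxima |

### 4.1 Incremental gradient methods

The first four bounds in the table do not involve $d$, but they grow polynomially with a condition number or with $1/\varepsilon$. In sufficiently high dimension such growth is unavoidable [20, 8]. RICE addresses the other regime, in which accuracy or conditioning is the limiting factor. Its reweighting of troublesome constraints goes back to Clarkson [9], and its control of the errors $e_i$ is in the spirit of Blackwell's approachability [3].

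### 4.2 Cutting-plane methods

The closest algorithm is that of Dong et al. [12]. They also move a feasible point toward the center of an outer approximation, querying one term at a time. They certify feasibility by convex hulls of verified points and pay for the dimension of each term separately. RICE shares one localization set among all the terms and certifies feasibility by Gaussians. Gaussian perturbations are also used to look beyond the current point in parallel optimization [6].

### 4.3 Steiner points

Bounding the motion of a Steiner point by the loss of mean width is a method of Bubeck, Klartag, Lee, Li and Sellke [7]. It has recently been applied to optimization in mismatched geometries [17, 16]. The linear estimates in Appendix A use this argument. We add the quadratic term in (3.1), the two nested Gaussians, and the adaptive matrices. Choosing a matrix by a log-determinant problem follows the constructions of John and Lewis [15].

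## 5 What's New: Sums, Maxima, and Feasibility

### 5.1 Averages and maxima

**Theorem 2.** *Let $f_1,\dots,f_n:\mathbb R^d\to\mathbb R$ be convex and $1$-Lipschitz. Let $\mathcal X$ be a known nonempty closed convex subset of the unit ball, and let $F=\frac1n\sum_if_i$ or $F=\max_if_i$. There is a randomized algorithm that, with probability at least $1-\delta$, finds $x\in\mathcal X$ with $F(x)\le\min_{\mathcal X}F+\varepsilon$. Its expected number of queries is*

$$O\Big(\big(d+nd^{2/3}\big)\log^{19}\frac{nd}{\varepsilon\delta}\Big).$$

*Proof.* We write $F=\sum_{j=1}^ma_jh_j$, where $a$ is a probability vector, and work with points $(x,\tau)\in\mathbb R^{d+m}$.

For an average, split the terms into $m=\min\{n,d\}$ nonempty groups of size at most $\lceil n/m\rceil$. Let $h_j$ be the average of group $j$, and use the $m$ sets $\{h_j(x)\le\tau_j\}$. For a maximum, take $m=1$ and $h_1=F$, and use the $n$ sets $\{f_i(x)\le\tau_1\}$. Subgradients provide the separating normals.

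After $n$ queries at the origin we may subtract constants so that every $h_j(0)=0$. Each set then contains the unit ball around $y^0=(0,2\cdot\mathbf 1)$, and $F^*=\min_{\mathcal X}F$ lies in $[-1,1]$.

For a level $\gamma\in[-1,1]$, run RICE with

$$\Omega_0=\{(x,\tau):\ \operatorname{dist}(x,\mathcal X)\le\varepsilon,\ \|\tau\|_\infty\le3,\ \langle a,\tau\rangle\le\gamma\}.$$

This set has diameter at most $6\sqrt{d+m}$. Let $x^*$ be a minimizer. If $\gamma\ge F^*+3\varepsilon$, then $\Omega_0\cap K$ contains the $\varepsilon$-ball around $(x^*,(h_j(x^*)+2\varepsilon)_j)$. So on the event in Theorem 1, FAIL implies $F^*>\gamma-3\varepsilon$.

If instead RICE returns $(x,\tau)$, then

$$F(x)\le\langle a,\tau\rangle\le2\alpha+(1-\alpha)\gamma\le\gamma+3\varepsilon,\qquad \operatorname{dist}(x,\mathcal X)\le3\varepsilon .$$

The projection of $x$ onto $\mathcal X$ therefore has value at most $\gamma+6\varepsilon$.

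Bisection on $\gamma$ gives error $10\varepsilon$ after $\lceil\log_2(2/\varepsilon)\rceil$ runs. We divide $\delta$ among the runs and rescale $\varepsilon$. Finally, $d+m\le2d$, and for averages $\lceil n/m\rceil(d+md^{2/3})=O(d+nd^{2/3})$. ∎

When $\varepsilon\le1/d$, a single function already requires $\Omega(d\log(1/\varepsilon))$ queries, even from randomized algorithms; see [5] and [18, Theorem 2.4]. Taking all the $f_i$ equal shows that **the query complexity is $\widetilde\Theta(d)$ for every $n\le d^{1/3}$.**

### 5.2 Projections without linear regularity

For randomized projections, the linear rate in [10] depends on a linear regularity constant of the sets. One projection gives both the value and a subgradient of a distance function, so Theorem 2 removes that dependence.

**Corollary 3.** *If $n$ closed convex subsets of $\mathbb R^d$ have a common point in the unit ball, then an expected $\widetilde O(d+nd^{2/3})$ projections suffice to find, with probability at least $1-\delta$, a point within $\varepsilon$ of all of them.*

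### 5.3 Sums of submodular functions

**Corollary 4.** *A sum of $n$ submodular functions on $d$ elements, each with values in $[-1,1]$, can be minimized to additive error $\varepsilon$, with probability at least $1-\delta$, using an expected $\widetilde O(d^2+nd^{5/3})$ evaluations of individual summands.*

*Proof.* Each Lovász extension is convex and $2\sqrt d$-Lipschitz, and a query to it costs $d+1$ evaluations. Apply Theorem 2 on the rescaled unit cube, and return the best level set of the output. ∎

The bound in [12] for summands of full support is $\widetilde O(nd^2)$.

## 6 Proof of Theorem 1

**Notation.** For $P\succ0$, the *depth* of $x$ in $C_i$ is

$$D_i(x,P)=\Phi^{-1}\big(\Pr[x+\zeta\in C_i]\big),\qquad\zeta\sim N(0,P^{-1}).$$

It is finite unless $C_i=\mathbb R^d$, in which case the depth bounds we need are trivial.

The proof uses five lemmas. We state them first and prove them afterwards.

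**Lemma 1 (Budget).** *Fit is well defined, and the initial triple is a state. Every state has $W\le\Lambda$. In a sequence of states, each following the previous one, the costs sum to at most $\Lambda$.*

**Lemma 2 (Movement).** *Suppose that Repair, started at $s=(\Omega,A,Q)$, returns $s'$ at cost $\chi$. Then*

$$\|c(s')-c(s)\|_A\le t\chi+2,\qquad \|c(s')-c(s)\|_Q^2\le4\chi,\qquad \log\frac{\det P(s')}{\det P(s)}\le\chi .$$

**Lemma 3 (Cuts at Gaussian points).** *Let $s=(\Omega,A,Q)$ be a state, and let $\zeta\sim N(0,P(s)^{-1})$. With probability at least $1-e^{-t^2/2}$, the following holds for all $x$ and all $g\neq0$. If*

$$\langle g,x-c(s)-\zeta\rangle\le2\|g\|_{A^{-1}}$$

*and $\Omega'=\{x'\in\Omega:\langle g,x'-x\rangle\le0\}$ is nonempty, then $W(\Omega',A,Q)\le W(s)-1$.*

**Lemma 4 (Depth).** *Let $P'\succeq P\succ0$.*

- *(a) $D_i(\cdot,P)$ is concave, and it is $1$-Lipschitz for $\|\cdot\|_P$.*
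- *(b) If $D_i(x,P)\ge0$, then $D_i(x,P')\ge D_i(x,P)$.*
- *(c) If $D_i(x,P')\ge2$, then $D_i(x,P)\ge2-10\log(\det P'/\det P)$.*
- *(d) If $D_i(x,P)>0$, then $x\in C_i$. Moreover, for $\zeta\sim N(0,P^{-1})$, the point $x+\zeta$ is within $\|\cdot\|_P$-distance $t$ of $C_i$ with probability at least $1-e^{-t^2/2}$.*

**Lemma 5 (Feedback).** *At the end of every epoch, $\|e_i\|_{P_0}\le T/(2\theta)$ and $b_i\le T/20$ for all $i$.*

### Part 1: the number of queries

If a call to Repair halts with FAIL, define its cost using the last state $s'$ it reached. Every call then makes at most $t^3(1+\chi)$ queries.

Number the iterations consecutively across epochs. Let $Y_k$ be the cost of the change made to $s$ in iteration $k$, counting an incremental step that halts. Lemma 1 gives $\sum_kY_k\le\Lambda$.

Condition on the history before iteration $k$. Let $\bar Y_k$ be the conditional mean of $Y_k$, and let $m_i$ be the conditional mean cost of $\mathrm{Repair}(s,i,v_i)$. This call has the same distribution in a pass as in an incremental step. An incremental step occurs with probability at least $1/2$, so

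$$\sum_i\pi_im_i\le4\bar Y_k,\qquad \frac1n\sum_im_i\le4\bar Y_k,\qquad \mathbb E\sum_k\bar Y_k\le\Lambda. \tag{6.1}$$

At most one pass halts. The other passes are of three kinds.

- At most $\lceil2t/\theta\rceil\,T=O(t^{15}d^{2/3})$ are accepted.
- At most $\Lambda/d^{1/3}$ violate the first condition in (3.3), since each of these has $Y_k>d^{1/3}$.
- The rest violate the second condition. By Markov's inequality and (6.1), iteration $k$ is such a pass with conditional probability at most $8t\bar Y_k/(n+1)$.

The expected number of passes is therefore

$$N=O\big(t^{15}d^{2/3}+t^6d/n\big).$$

Each iteration is a pass with probability $1/(n+1)$, independently of the past. So the expected number of incremental steps is $nN$, and the expected number of calls to Repair is at most $2nN$.

The calls in incremental steps have total cost at most $\Lambda$. By (6.1), the calls in passes have expected total cost at most $4\Lambda$. The expected number of queries is thus at most $t^3(2nN+5\Lambda)$, which proves Part 1.

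### Part 2: correctness

**Exceptional events.** Consider a test for $C_i$ made at a state $s'$, and write $P'=P(s')$. We exclude three events:

1. Some draw $\zeta$ violates the conclusion of Lemma 3.
2. $D_i(y,P')>0$, but some $y+\zeta$ is at $\|\cdot\|_{P'}$-distance more than $t$ from $C_i$.
3. The test succeeds although $D_i(y+\theta(u-y),P')<2$.

The first two have conditional probability at most $e^{-t^2/2}$ per draw. The third has conditional probability at most $\Phi(2)^{t^3}\le e^{-t^2/2}$. By Part 1 the expected number of draws is at most $e^{2t}$. So the probability that any of these events ever occurs is at most $3e^{2t-t^2/2}\le\delta$. Assume from now on that none does.

We prove by induction that, before and after each epoch,

$$D_i(y,P(s))\ge1\quad\text{for all }i. \tag{6.2}$$

Initially $P(s)\succeq t^8dI$, so $\Pr[\|\zeta\|>1]\le t^{-8}$. Since $C_i$ contains the unit ball around $y^0$, (6.2) holds. Now suppose that it holds at the start of an epoch.

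**Every cut makes progress.** Suppose that a test at $s'=(\Omega',A',Q')$ rejects $x=y+\theta(u-y)+\zeta$ with normal $g$. Since $P'\succeq P_0$, Lemma 4(b) gives $D_i(y,P')\ge1$. Hence some $x'\in C_i$ has $\|y+\zeta-x'\|_{P'}\le t$. Because $\langle g,x'-x\rangle\le0$,

$$\theta\langle g,y-u\rangle=\langle g,y+\zeta-x\rangle\le\langle g,y+\zeta-x'\rangle\le t\|g\|_{P'^{-1}}\le\theta\|g\|_{A'^{-1}} .$$

Also $\|u-c(s')\|_{A'}\le1$. Indeed, in the first test $A'=A$ and this vector is $v_i$, and in later tests it is zero. Since

$$x-c(s')-\zeta=(1-\theta)(y-u)+\big(u-c(s')\big),$$

Lemma 3 applies. A cut that leaves a nonempty set therefore lowers $J$ by at least $1$ with $(A',Q')$ held fixed. This pair is feasible in the refit, so Step 3 of Repair does not halt. All cuts are valid for $K$, so Step 2 can halt only if $\Omega_0\cap K$ contains no $\varepsilon$-ball.

**The depth is restored.** Fix $i$. For the $k$th accepted pass of the epoch, let $P_k=P(s)$ at its start, and let $u^k$ and $\chi^k$ be the outputs of its call for $C_i$. Then $P_0\preceq P_1\preceq\dots\preceq P_T$. Put

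$$x_0=y-\theta e_i/T,\qquad x_k=y+\theta(u^k-y)\quad(1\le k\le T),$$

where $e_i$ has its final value. Since $e_i=\sum_ku^k-T\bar c$, the new iterate is

$$y^+=\frac12x_0+\frac1{2T}\sum_{k=1}^Tx_k .$$

Lemmas 4(a) and 5 give $D_i(x_0,P_0)\ge1/2$. The point $x_k$ passed its test, so Lemmas 2 and 4(c) give $D_i(x_k,P_k)\ge2-10\chi^k$.

We combine these points in chronological order. Let $\mu_j=\frac12+\frac j{2T}$ and $\bar x_j=\mu_j^{-1}\big(\frac12x_0+\frac1{2T}\sum_{k=1}^jx_k\big)$. We claim that

$$\mu_jD_i(\bar x_j,P_j)\ \ge\ \frac14+\frac1{2T}\sum_{k=1}^j(2-10\chi^k). \tag{6.3}$$

This holds for $j=0$. The right side is always nonnegative, because $\sum_k\chi^k=b_i\le T/20$. So Lemma 4(b) lets us replace $P_j$ by $P_{j+1}$ in (6.3), and concavity then gives (6.3) for $j+1$.

At $j=T$ we obtain $D_i(y^+,P_T)\ge\frac14+1-\frac14=1$. One more use of Lemma 4(b) gives (6.2).

**The output.** By (6.2) and Lemma 4(d), the final $y$ lies in $K$. All recorded centers lie in $\Omega_0$, and the weight left on $y^0$ is $(1-\theta/2)^{\lceil2t/\theta\rceil}\le e^{-t}\le\varepsilon$. This proves Part 2. ∎

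### Proof of Lemma 5

Consider an accepted pass at $s=(\Omega,A,Q)$, and put $h_i=u_i-c(s)$. We first show that

$$\langle\xi_i,h_i\rangle\le\omega_i(2t\chi_i-1),\qquad \lambda^2\|h_i\|_{P_0}^2\le\kappa(1+\chi_i). \tag{6.4}$$

We use the two cases of (3.2). If $\chi_i=0$, then $h_i=v_i$. Hence $\langle\xi_i,h_i\rangle=-\omega_i$ and $\|h_i\|_{P(s)}^2\le t^8d$. If $1\le\chi_i\le d^{1/3}$, Lemma 2 gives

$$\|h_i\|_{A+Q}\le t\chi_i+2+2\sqrt{\chi_i}\le2t\chi_i-1,\qquad \|h_i\|_{P(s)}^2\le t^8\big(4d\chi_i+4t^2d^{2/3}\chi_i^2\big)\le t^{11}d\chi_i .$$

Since $P_0\preceq P(s)$ and $\lambda^2t^{11}d=\kappa$, (6.4) follows in both cases.

Let $\ell_i=r_i+t\kappa b_i$, and let $\Delta$ denote the change caused by this pass. From the definition of $r_i$,

$$\Delta r_i\le\langle\xi_i,h_i\rangle+\tfrac12\lambda^2\|h_i\|_{P_0}^2,\qquad |\Delta r_i|\le\lambda\|h_i\|_{P_0}.$$

Since $\kappa\chi_i\le t^{-13}$, we have $|\Delta\ell_i|\le1$. The inequality $e^x\le1+x+x^2$ and (6.4) now give

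$$e^{\Delta\ell_i}\le1+\langle\xi_i,h_i\rangle+3\kappa+2t\kappa\chi_i\le1+4\kappa+(\kappa+\omega_i)(2t\chi_i-1).$$

Multiply by $e^{\ell_i}$ and sum over $i$. By the choice of $\pi$ and (3.3), the last terms have a nonpositive sum. So each accepted pass multiplies $\sum_ie^{\ell_i}$ by at most $1+4\kappa$, and no other iteration changes it.

The sum starts at $en$, so at the end of the epoch $\ell_i\le1+\log n+4\kappa T\le6t$. Therefore

$$\|e_i\|_{P_0}\le\frac{6t}\lambda=6t^{13}d^{2/3}\le\frac T{2\theta},\qquad b_i\le\frac6\kappa\le\frac T{20}.\qquad∎$$

## 7 Future Work

We have not shown that $d^{2/3}$ passes are necessary. In our analysis the exponent comes from a balance. Rejecting passes of cost above $H$ wastes $\widetilde O(d/H)$ of them, while absorbing passes of cost $H$ takes about $\sqrt{dH}$. It is natural to ask whether $\widetilde O(d+n\sqrt d)$ queries suffice for all $n$ and $d$.

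We have also made no attempt to bound the arithmetic cost of RICE or to reduce its logarithmic factors. A practical method would need a cheaper center that still satisfies Lemmas 1–3.

Finally, SMART allows general operators and delayed updates. RICE uses the convexity of each term, and Repair is sequential. We do not know which of these features can be relaxed at the same query cost.

## Appendix A. Properties of the Center

### A.1 Preliminaries

Let $\varphi(w)=\max_{x\in\Omega}\{\langle w,x\rangle+\frac12\|x\|_Q^2\}$. This function is convex and Lipschitz. For almost every $w$ the maximizer is unique and equals $\nabla\varphi(w)$. With $\psi(w)=\mathbb E\,\varphi(w+z')$, we have

$$G(w)=\min_a\big\{\psi(w-Qa)+\tfrac12\|a\|_Q^2\big\}.$$

Thus $G$ is a Moreau envelope of the smooth convex function $\psi$. It is convex, the minimizer $a(w)$ is unique, and

$$\nabla G(w)=a(w)=\nabla\psi(w-Qa(w))\in\Omega,\qquad G(w+h)\le G(w)+\langle a(w),h\rangle+\tfrac12\|h\|_{Q^{-1}}^2. \tag{A.1}$$

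Let $X\in\Omega$ be the almost surely unique maximizer in

$$W=\mathbb E\max_{x\in\Omega}\big\{\langle z+z',x\rangle+\tfrac12\|x-a(z)\|_Q^2\big\}. \tag{A.2}$$

By (A.1), $\mathbb E[X\mid z]=a(z)$, so $\mathbb EX=c$. Replacing $a(z)$ in (A.2) by any other function of $z$ can only increase the right side.

Fix $x,x'\in\Omega$. Dropping the quadratic term in (A.2) and maximizing over these two points gives $W\ge\|x-x'\|_A/\sqrt\pi$. Replacing the maximum by the average over the two points gives $W\ge\|x-x'\|_Q^2/8$. Hence

$$\|x-x'\|_A\le2W,\qquad\|x-x'\|_Q^2\le8W. \tag{A.3}$$

We also need a tail estimate. If $\eta$ is a centered Gaussian of variance at most $2$, and $Y$ is any random variable with $\mathbb EY^2\le e^{10t}$, then

$$\mathbb E[\eta Y]\le t\,\mathbb E|Y|+1. \tag{A.4}$$

Indeed, by Cauchy–Schwarz the event $|\eta|>t$ contributes $O(e^{5t-t^2/16})$. Note that $\Lambda\le e^{2t}$.

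### A.2 Proof of Lemma 1

If $\Omega$ contains an $\varepsilon$-ball, (A.3) gives $A\preceq(W/\varepsilon)^2I$ and $Q\preceq(2W/\varepsilon^2)I$. With $\rho=W/d$, it follows that

$$V/d\le(2t^3+1)(\log\rho+2t). \tag{A.5}$$

So $J$ is coercive on $\{A,Q\succeq I\}$. It is also continuous, so Fit is well defined.

Taking $a$ to be a fixed point of $\Omega_0$ gives $J(\Omega_0,I,I)\le\sqrt{2d}\cdot6\sqrt d+18d\le td$. The initial triple is therefore a state.

For any state, $\rho\le t+V/d$. Together with (A.5), this gives $W\le5dt^4$ and $V\le5dt^4$. Costs telescope, and $W,V\ge0$. So the total cost of a sequence is at most $td+10dt^4\le\Lambda$. ∎

### A.3 Proof of Lemma 2

**Lemma A.1 (Comparison).** *Suppose that $\emptyset\neq\Omega_2\subseteq\Omega_1$, $A_2\preceq A_1$, $Q_2\preceq Q_1$ and $W_1\le\Lambda$. Then $\Delta=W_1-W_2\ge0$, and*

$$\|c_1-c_2\|_{Q_2}^2\le2\Delta,\qquad\|c_1-c_2\|_{A_2}\le t\Delta+1 .$$

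*Proof.* The function $G$ increases with $\Omega$ and with $Q$. By Jensen's inequality it also increases with $A$. Let $\widetilde G(w)=\mathbb E\,G_1(w+z'')$, where $z''\sim N(0,A_1-A_2)$. Then $\widetilde G\ge G_1\ge G_2$.

For $z\sim N(0,A_2)$, we have $W_1=\mathbb E\widetilde G(z)$ and $c_1=\mathbb E\nabla\widetilde G(z)$. So $Y=\widetilde G(z)-G_2(z)$ is nonnegative and has mean $\Delta$.

By convexity and (A.1), for every $h$,

$$G_2(z)+\langle\nabla G_2(z),h\rangle\le\widetilde G(z+h)\le\widetilde G(z)+\langle\nabla\widetilde G(z),h\rangle+\tfrac12\|h\|_{Q_2^{-1}}^2 .$$

Optimizing over $h$ gives $Y\ge\frac12\|\nabla\widetilde G(z)-\nabla G_2(z)\|_{Q_2}^2$. Jensen's inequality yields the first bound.

Both gradients lie in $\Omega_1$. By (A.3) and the Gaussian Poincaré inequality, $\operatorname{Var}Y\le4W_1^2$, so $\mathbb EY^2\le5\Lambda^2$. For $\|h\|_{A_2}=1$, Gaussian integration by parts gives

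$$\langle h,A_2(c_1-c_2)\rangle=\mathbb E[\langle h,z\rangle Y].$$

Since $\langle h,z\rangle$ is standard normal, (A.4) yields the second bound. ∎

We now prove Lemma 2. If there was no cut, there is nothing to prove. Otherwise $s'=(\Omega',A',Q')=\mathrm{Fit}(\Omega';A,Q)$. Let $\widehat W=W(\Omega',A,Q)$, and put

$$\Delta_1=W(s)-\widehat W,\qquad\Delta_2=W(s')-\widehat W .$$

The pair $(A,Q)$ is feasible in this fit, so $J(s')\le\widehat W-V(s)$. This inequality can be written in either of the forms

$$\Delta_1\le J(s)-J(s'),\qquad\Delta_2\le V(s')-V(s).$$

Hence $\Delta_1+\Delta_2\le\chi$. Use Lemma A.1 to compare both $s$ and $s'$ with $(\Omega',A,Q)$. The triangle inequality then gives the two bounds on $c(s')-c(s)$.

For the determinant, let $M'\succeq M\succ0$ and $S\succeq0$. Differentiating along the segment from $M$ to $M'$ shows that

$$\log\frac{\det(M'+S)}{\det(M+S)}\le\log\frac{\det M'}{\det M}.$$

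Applying this to each summand of $P$ gives $\log(\det P(s')/\det P(s))\le V(s')-V(s)\le\chi$. ∎

### A.4 Proof of Lemma 3

Normalize $\|g\|_{A^{-1}}=1$, and write $\sigma(g)=\mathbb E|\langle g,X-c\rangle|$. By (A.3), $|\langle g,X-c\rangle|\le2\Lambda$.

**Step 1: $X$ is spread in every direction.** Since $s$ is an output of Fit, enlarging $A$ or $Q$ cannot decrease $J$.

For $\beta\ge0$, apply the map $w\mapsto w+\beta\langle A^{-1}g,w\rangle g$ to $z$ and $z'$. Their covariance becomes $A+(2\beta+\beta^2)gg^\top$, and $V$ increases by $2t^3\log(1+\beta)$. Keeping the old $a(z)$ in (A.2) gives an upper bound on the new $W$ that is exact at $\beta=0$.

The maximizer is almost surely unique, so this upper bound has derivative $\mathbb E[\eta\langle g,X\rangle]$ at zero, where $\eta=\langle A^{-1}g,z+z'\rangle\sim N(0,2)$. By (A.4),

$$2t^3\le\mathbb E[\eta\langle g,X-c\rangle]\le t\sigma(g)+1 .$$

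Next replace $Q$ by $Q+\beta gg^\top$. The same argument gives

$$\|g\|_{Q^{-1}}^2\le\tfrac12\mathbb E\langle g,X-a(z)\rangle^2\le\tfrac12\operatorname{Var}\langle g,X\rangle .$$

With $\Sigma=\operatorname{Cov}X$, we conclude that

$$\sigma(g)\ge t^2,\qquad\Sigma\succeq Q^{-1}. \tag{A.6}$$

**Step 2: $\zeta$ is small compared with this spread.** Take $\zeta$ independent of $X$, and let $U=\langle X-c,\Sigma^{-1}\zeta\rangle$. By (A.6),

$$\Sigma^{-1}P^{-1}\Sigma^{-1}\preceq t^{-8}d^{-1}\Sigma^{-1}\preceq t^{-8}d^{-1}Q .$$

So by (A.3), given $X$, the variable $U$ is a centered Gaussian of variance at most $8t^{-3}$.

Let $R(\zeta)=\mathbb E_X(|U|-\frac18)_+$. Then $\mathbb ER\le e^{-t^3/1024}$. By Markov's inequality, $2\Lambda R\le1$ with probability at least $1-e^{-t^2/2}$. On that event, for all normalized $g$ simultaneously,

$$\langle g,\zeta\rangle=\mathbb E_X\big[\langle g,X-c\rangle U\big]\le\sigma(g)/8+1 .$$

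Put $b=\langle g,x\rangle$. The hypothesis of the lemma and (A.6) now give $b-\langle g,c\rangle\le\sigma(g)/8+3\le\sigma(g)/4$. Since $\mathbb E\langle g,X-c\rangle_+=\sigma(g)/2$,

$$\mathbb E\big(\langle g,X\rangle-b\big)_+\ge\sigma(g)/4\ge t^2/4. \tag{A.7}$$

**Step 3: the cut lowers $W$.** Fix such $g$ and $b$. Keep $a(z)$ in (A.2), and restrict the maximum to $\Omega'$. Let $X'$ be the new maximizer, and let $Y\ge0$ be the decrease in the maximum. Then

$$W(\Omega',A,Q)\le W-\mathbb EY .$$

Almost surely, $X'=X$ when $\langle g,X\rangle\le b$, and $\langle g,X'\rangle\le b$ otherwise. Hence $\langle g,X-X'\rangle\ge(\langle g,X\rangle-b)_+$.

The gradient of $Y$ in $z'$ is $X-X'$. By (A.3), $Y\le2\Lambda\|z+z'\|_{A^{-1}}+4\Lambda$, so $\mathbb EY^2\le e^{10t}$. Gaussian integration by parts, (A.7) and (A.4) give

$$\frac{t^2}4\le\mathbb E\langle g,X-X'\rangle=\mathbb E\big[\langle A^{-1}g,z'\rangle Y\big]\le t\,\mathbb EY+1 .$$

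Thus $\mathbb EY\ge1$. ∎

## Appendix B. Proof of Lemma 4

Let $\nu$ be standard Gaussian measure. We use two classical facts.

- **Ehrhard's inequality [13].** For convex sets $S,S'$ and $\beta\in[0,1]$,
$$\Phi^{-1}\big(\nu(\beta S+(1-\beta)S')\big)\ge\beta\,\Phi^{-1}(\nu(S))+(1-\beta)\,\Phi^{-1}(\nu(S')).$$
- **Gaussian isoperimetry [4].** If $\nu(S)\ge1/2$, then the $t$-neighborhood of $S$ has measure at least $\Phi(t)\ge1-e^{-t^2/2}$.

**(a)** Apply Ehrhard's inequality to the sets $P^{1/2}(C_i-x)$ to get concavity. By the Neyman–Pearson lemma, among sets of a given Gaussian measure, halfspaces have the extreme measures under a shift of the mean. This gives the Lipschitz bound.

**(b)** Let $\zeta'\sim N(0,P^{-1}-P'^{-1})$, and let $h$ be a supergradient of $D_i(\cdot,P')$ at $x$. Then

$$\Phi(D_i(x,P))=\mathbb E\,\Phi\big(D_i(x+\zeta',P')\big)\le\mathbb E\,\Phi\big(D_i(x,P')+\langle h,\zeta'\rangle\big)=\Phi\bigg(\frac{D_i(x,P')}{\sqrt{1+\operatorname{Var}\langle h,\zeta'\rangle}}\bigg).$$

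If $D_i(x,P)\ge0$, this forces $D_i(x,P')\ge D_i(x,P)$.

**(c)** The density of $N(0,P^{-1})$ is at least $(\det P/\det P')^{1/2}$ times that of $N(0,P'^{-1})$. Hence

$$\log\Phi(D_i(x,P))\ge\log\Phi(2)-\tfrac12\log\frac{\det P'}{\det P}.$$

The function $\log\Phi$ is concave, and its slope at $2$ exceeds $1/20$. The claim follows.

**(d)** If $x\notin C_i$, separation gives $\Pr[x+\zeta\in C_i]\le1/2$, so $D_i(x,P)\le0$. The second statement is Gaussian isoperimetry applied to $P^{1/2}(C_i-x)$. ∎
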